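\documentclass[11pt, letterpaper, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{pdef}[thm]{Proposition-Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sP}{\mathsf P}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\D}{\Delta}
\newcommand{\pD}{\partial\Delta}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sk}{sk}

\begin{document}

\title{Linearization of higher Lie groupoids and singular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper Lie $n$-groupoid is Morita equivalent near each orbit to its linear model. This follows from a slice theorem valid in every Lie $n$-groupoid. We also prove that a singular foliation is linearizable around a compact leaf with compact holonomy, in particular at a zero with compact semisimple isotropy algebra.
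\end{abstract}
\maketitle

\section{Introduction}

A symmetry has a first order approximation along each of its orbits, given by a linear representation of the isotropy. The linearization problem asks for the way back:
\[
\boxed{\text{symmetry near an orbit}}
\quad
\begin{matrix}\xrightarrow{\ \ \text{first order}\ \ }\\[-1ex] \xleftarrow[\text{linearization?}]{}\end{matrix}
\quad
\boxed{\text{isotropy and normal representation}}
\]
For actions of compact groups the answer is Bochner's theorem. For more flexible symmetries the problem is much harder. It was solved for Poisson structures with compact semisimple isotropy by Conn \cite{conn} (see also \cite{cf}), for compact Levi factors of Lie algebroids by Monnier--Zung \cite{mz}, and for proper Lie groupoids by Weinstein \cite{weinstein} and Zung \cite{zung}, with later proofs in \cite{cs, dhf, meinrenken}. The counterpart for algebraic stacks is the slice theorem of Alper--Hall--Rydh \cite{ahr}.

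The global object attached to an infinitesimal or local symmetry is, however, seldom a Lie groupoid. Already a local Lie groupoid extends in general only to a Lie $2$-groupoid, for instance by Zhu's Kan replacement \cite{z:kan}. The passage between infinitesimal, local and global higher symmetries has been studied by Henriques \cite{henriques}, \v Severa--\v Sira\v n \cite{ss}, Rogers--Wolfson \cite{rw} and Cabrera--del Hoyo \cite{cdh}, among others. One of the main reasons for wanting a global object is that one can average over it and obtain normal forms. To our knowledge this step has not been made for higher groupoids, whose multiplication is neither single valued nor associative. We make it here.

We describe higher groupoids as simplicial manifolds. Let $\D[m]$ be the simplicial $m$-simplex, $\pD[m]$ its boundary and $\Lambda[m,j]$ its horns. Manifolds are Hausdorff, second countable and of bounded dimension, and $1\le n<\infty$. An edge $g$ points from $d_0g$ to $d_1g$.

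\begin{defi}
A \emph{Lie $n$-groupoid} is a simplicial manifold $X$ whose horn projections $X_m\to\hom(\Lambda[m,j],X)$ are surjective submersions for $m\ge1$ and diffeomorphisms for $m>n$. It is a \emph{Lie $n$-group} if $X_0$ is a point.
\end{defi}

We call two simplices \emph{homotopic} if they are homotopic relative to their boundary in the underlying Kan complex.

\begin{defi}\label{def:proper}
$X$ is \emph{proper} if for every $m\ge1$ and every compact $C\subset\hom(\pD[m],X)$ there is a compact $C'\subset X_m$ such that each simplex with boundary in $C$ is homotopic to one in $C'$. A proper Lie $n$-group is called \emph{compact}.
\end{defi}

For the nerve of a Lie groupoid this is properness of the map (source, target). The homotopy groups of a compact Lie $n$-group are compact Lie groups (Lemma \ref{lemma:quot}), although its levels need not be compact. A finite dimensional string $2$-group \cite{sp} is the example to keep in mind.

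Each point $x\in X_0$ has an isotropy Lie $n$-group $G_x$, which acts linearly on the normal space $N_x$ of the orbit. We prove the following.
\begin{enumerate}
\item[(A)] In any Lie $n$-groupoid $X$, a morphism $K\to G_x$ from a compact Lie $n$-group extends to a generalized morphism $K\ltimes B\to X$ which embeds a ball $B\subset N_x$ as a slice (Theorem \ref{thm:slice}). No properness of $X$ or compactness of $G_x$ is assumed. We know of no earlier statement of this, even for $n=1$.
\item[(B)] If $X$ is proper, its restriction to a saturated neighbourhood of the orbit of $x$ is Morita equivalent to $G_x\ltimes N_x$ (Theorem \ref{thm:lin}). For $n=1$ this is the Morita invariant form of the Weinstein--Zung theorem.
\item[(C)] A singular foliation is isomorphic to its linearization around any compact leaf with compact holonomy group (Theorem \ref{thm:fol}). In particular Conn's theorem holds for singular foliations (Corollary \ref{cor:conn}).
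\end{enumerate}
Formal linearization theorems for singular foliations are due to Cerveau \cite{cerveau} and Laurent-Gengoux--Ryvkin \cite{lr}. The smooth problem is raised by Androulidakis--Zambon \cite{az2} and is among the open questions in \cite{llr}. In (C) the foliation need not come from a Lie algebroid or a higher Lie algebroid.

The proofs rest on two substitutes for Haar measure. On a compact Lie $n$-group we construct a random cone over each simplex, compatible with faces. It turns the problem into an ordinary differential equation for a map \emph{out of} the linear model. Since the source of this map is fixed, no derivatives are lost; the same feature is used for maps out of simplices in \cite{ss}. For a singular foliation we use the stationary measure of a random walk, which exists without any associativity.

\section{Definitions}\label{sec:defi}

For a manifold $T$ and $t\in T$, let $X(T)_t$ be the simplicial set of germs at $t$ of smooth maps $T\to X_\bullet$. If $X$ is a Lie $n$-groupoid, this is a Kan complex. Since the horn projections are submersions, the maps
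\begin{equation}\label{eq:fib}
X(T)_t\longrightarrow X,\qquad TX\longrightarrow X
\end{equation}
are Kan fibrations of simplicial sets. A smooth simplicial map is a \emph{weak equivalence} if it is one on all these complexes of germs. Uniqueness of fillers implies that homotopic $m$-simplices are equal for $m\ge n$, and that
\begin{equation}\label{eq:cosk}
X_m=\hom(\pD[m],X)\qquad(m\ge n+2).
\end{equation}
The homotopies between $m$-simplices form a manifold
\[
R_m=\{z\in X_{m+1}: d_iz=s_{m-1}d_id_mz\text{ for }i<m\}.
\]
Its two projections $d_m,d_{m+1}:R_m\to X_m$ are submersions, being pull-backs of horn projections.

\subsection{The linear model}

The fibre of $TX\to X$ over a vertex $x$ is a simplicial vector space. Its $\pi_0$ is a quotient $N_x$ of $T_xX_0$, the \emph{normal space}. Transport along an edge $g$ is a linear isomorphism $N_{d_0g}\to N_{d_1g}$, multiplicative on $2$-simplices. Two tangent vectors are the ends of a vector in $T_gX_1$ exactly when their classes correspond under this isomorphism.

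For $S\subset X_0$ let $X|_S$ consist of the simplices with all vertices in $S$, and put $G_x=X|_{\{x\}}$.

\begin{lemma}\label{lemma:slice}
Let $S$ be a sufficiently small submanifold through $x$ with $T_xS\cong N_x$. Then the union $\widetilde S$ of the orbits meeting $S$ is open, $X|_S$ is a Lie $n$-groupoid, and $X|_S\to X|_{\widetilde S}$ is a weak equivalence. Moreover $G_x$ is a Lie $n$-group, and $(G_x)_m$ is open in the fibre over $x$ of the initial vertex map $(X|_S)_m\to S$. If $X$ is proper, so are $X|_S$ and $G_x$.
\end{lemma}
\begin{proof}
We may assume that $T_yS\to N_y$ is onto for all $y\in S$. By the description of $T_gX_1$ above, $d_1:d_0^{-1}S\to X_0$ and $d_0:d_1^{-1}S\to X_0$ are submersions. So $\widetilde S$ is open, and $(X|_S)_1$ is a manifold with two submersions to $S$. Both $X_m$ and $\hom(\Lambda[m,j],X)$ submerse onto the space of the $m$ edges at the vertex $j$, and the higher Kan conditions for $X|_S$ follow by base change. On germs, $X|_S$ is a full subcomplex of $X|_{\widetilde S}$ meeting every component.

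If $y\in S$ is in the orbit of $x$, then $T_yS\cong N_y$ by dimension. So if one end of a vector tangent to $(X|_S)_1$ at an edge between $x$ and $y$ vanishes, so does the other. Hence all vertices are locally constant on the fibre in the statement, which gives the claims about $G_x$. Properness passes to restrictions by definition.
\end{proof}

Let a Lie $n$-group $K$ act linearly on $V$, by a smooth map $K_1\to GL(V)$ multiplicative on $2$-simplices. The Lie $n$-groupoid $K\ltimes V$ has $m$-simplices $(y,v)\in K_m\times V$. The $i$-th vertex of $(y,v)$ is $y_{0i}^{-1}v$, where $y_{0i}$ is the edge of $y$ from $i$ to $0$, and this determines the structure maps. We call $G_x\ltimes N_x$ the {\bf linear model} of $X$ at $x$.

\subsection{Haar systems}

We first need to know that compact Lie $n$-groups have smooth quotients.

\begin{lemma}\label{lemma:quot}
Let $K$ be a compact Lie $n$-group and $m\ge1$. The set $\bar K_m$ of homotopy classes of $m$-simplices is a manifold, $K_m\to\bar K_m$ is a submersion, and homotopy classes of $m$-simplices of $K(T)_t$ are the same as germs of maps to $\bar K_m$. The homotopy group $\pi_m\subset\bar K_m$ is a compact Lie group.
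\end{lemma}
\begin{proof}
Write $\partial=(d_0,\dots,d_m)$ on $K_m$.

Step 1: \emph{$\partial$ has locally constant rank.} This is trivial for $m=1$. Let $m\ge2$ and $y\in K_m$. Let $\mathfrak k$ be the fibre of $TK\to K$, and $D_y$ the vector space of lifts of $\partial y$ to $TK$. The obstruction to extending such a lift over $y$ gives the first of two exact sequences of vector spaces, and restriction to a horn gives the second:
\begin{gather*}
0\to\ker T_y\partial\to T_yK_m\to D_y\to\pi_{m-1}(\mathfrak k)\to0,\\
0\to\ker T_{d_0y}\partial\to D_y\to T\hom(\Lambda[m,0],K)\to0 .
\end{gather*}
Here the last tangent space is taken at the horn of $y$. By induction $\dim\ker T_y\partial$ is locally constant.

Step 2: \emph{if $m\ge2$ and $\partial y=\partial y'$, some smooth germ $(K_m,y')\to(K_m,y)$ commutes with $\partial$.} Take $(T,t)=(K_m,y')$. We must lift $y$ along the fibration $K(T)_t\to K$, with boundary that of the identity germ. The obstruction lies in $\pi_{m-1}$ of the fibre. Its image in $\pi_{m-1}K(T)_t$ is trivial, because the identity germ fills this boundary. Constant germs give a section of the fibration, so the obstruction itself is trivial.

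Step 3. The kernel of the derivative of $R_m\to K_m\times K_m$ is $\ker T\partial$, so this map has locally constant rank. Let $E$ be its image. By properness in degree $m+1$, a sequence in $E$ which converges in $K_m\times K_m$ has a subsequence with a convergent lift to $R_m$. So $E$ is closed. By Step 2 the limit of the lift can be prescribed, so $R_m\to E$ is open. Therefore $E$ is a closed submanifold and $R_m\to E$ is a submersion. Godement's criterion now gives the manifold $\bar K_m$. The claim on germs holds because $K_m\to\bar K_m$ and $R_m\to E$ are surjective submersions. Finally $\pi_m$ is a fibre of $\partial$ on $\bar K_m$. It is a submanifold by Step 1, it is compact by properness, and it represents a sheaf of groups.
\end{proof}

In particular $\bar K_1=\pi_1$, so every representation of $K$ has an invariant inner product. For $m\ge2$ the usual action of $\pi_m$, based at the last vertex, on the classes of simplices with given boundary is a smooth action on $\bar K_m$.

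A \emph{smooth kernel} from a manifold $P$ to a manifold $P'$ is a family of probability measures $\theta_*(c_p)$, $p\in P$, of the following form. We have a submersion $W\to P$, a smooth map $\theta:W\to P'$, and a smooth probability density $c$ along the fibres whose support is proper over $P$. Smooth kernels compose, by fibre products. The map $\theta$ may also be given on the members of an open cover of $W$ separately, and weighted by a partition of unity.

A \emph{cone} over an $m$-simplex $y$ is an $(m+1)$-simplex $z$ with $d_{m+1}z=y$. Its last vertex is its \emph{tip}.

\begin{pdef}\label{pdef:haar}
Every compact Lie $n$-group $K$ has a {\bf Haar system}. By this we mean smooth kernels $y\mapsto\mu_y$ from $K_m$ to $K_{m+1}$, for $m\ge0$, such that $\mu_y$ is carried by the cones over $y$ and
\begin{equation}\label{eq:haar}
(d_i)_*\mu_y=\mu_{d_iy}\qquad(m\ge1,\ 0\le i\le m).
\end{equation}
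\end{pdef}
\begin{proof}
Call a face of $\D[m+1]$ \emph{new} if it contains the tip. A \emph{$k$-cone} over $y$ is the family of new faces of dimension $\le k$ of some cone over $y$. There is just one $0$-cone. Fix a $(k-1)$-cone $\gamma$, and let $P(\gamma)$ be the set of families $([z_\sigma])_\sigma$ of elements of $\bar K_k$, where $\sigma$ runs over the new $k$-faces and $z$ is a cone extending $\gamma$.

Cones over $y$ are the sections of a Kan fibration over $\D[m]$, and $k$-cones are the extendable sections over $\sk_{k-1}\D[m]$. This skeleton is contractible inside $\sk_k\D[m]$. So a choice of new $k$-faces is a $k$-cone if and only if each new $(k+1)$-face can be filled. By the homotopy addition theorem we obtain, in any Kan complex with one vertex:
\begin{enumerate}
\item[(i)] $P(\gamma)$ is a torsor under a group $Z_k$. For $k=1$ it is $\pi_1$, acting at the tip on all new edges at once. For $k\ge2$ it is the group of $k$-cocycles of $(\D[m+1],\D[m])$ with values in $\pi_k$, based at the tip.
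\item[(ii)] Any choice of representatives of an element of $P(\gamma)$ is a $k$-cone.
\end{enumerate}

Fix smooth probability densities $\nu_k$ with proper support along the fibres of $K_k\to\bar K_k$. We build a random cone in steps $k=1,\dots,m+1$. Given $\gamma$, choose a point of $P(\gamma)$ according to the Haar measure of the compact group $Z_k$. Then choose representatives of its entries independently, according to $\nu_k$. Let $\mu_y$ be the law of the result.

Restriction from $y$ to $d_iy$ is a surjective homomorphism on the groups $Z_k$ and an equivariant map on the torsors. So it preserves Haar measures, and takes the process over $y$ to the process over $d_iy$. This proves \eqref{eq:haar}.

For smoothness we carry a whole cone along, starting from $s_my$. For step $k$ consider
\[
W=\{(z,a,(x_\sigma)) : z\in K_{m+1},\ a\in Z_k,\ x_\sigma\in K_k,\ [x_\sigma]=a_\sigma\cdot[z_\sigma]\}.
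\]
It submerses onto $K_{m+1}$, and the Haar measure and $\nu_k$ give a fibre density with proper support. By Lemma \ref{lemma:quot} we may apply (i) and (ii) to the Kan complexes $K(W)_w$. Thus locally on $W$ there is a smooth choice of a cone with the same base and $(k-1)$-cone as $z$, and with new $k$-faces $x_\sigma$. With a partition of unity this gives a smooth kernel from $K_{m+1}$ to itself. The composite of these kernels, applied to $s_my$, is $\mu_y$.
\end{proof}

\subsection{Bounded models}

To have uniform estimates we replace $K$ by a relatively compact part of it.

\begin{lemma}\label{lemma:full}
Let $W$ be an open simplicial submanifold of a Lie $n$-groupoid $X$, with $W_0=X_0$. Suppose that each simplex of $X$ with faces in $W$ is homotopic to a simplex of $W$. Then $W$ is a Lie $n$-groupoid and $W\to X$ is a weak equivalence.
\end{lemma}
\begin{proof}
To fill a horn of $W$, fill it in $X$, move the missing face into $W$, and then move the filler into $W$. The other Kan conditions follow by openness. Since $W$ is open and $R_m\to X_m$ is a submersion, the hypothesis also holds for germs. So all relative homotopy groups of $(X(T)_t,W(T)_t)$ vanish.
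\end{proof}

A {\bf bounded model} of a compact Lie $n$-group $K$ is given inductively by
\[
\Omega_0=pt,\qquad\Omega_m=\{y\in O_m:\text{ all faces of $y$ lie in }\Omega_{m-1}\}.
\]
Here $O_m\subset K_m$ is open and relatively compact, contains the degeneracies of $\overline\Omega_{m-1}$, and meets the homotopy class of every simplex with faces in $\overline\Omega_{m-1}$. Such sets exist by Definition \ref{def:proper}. By Lemma \ref{lemma:full}, $\Omega\ltimes B\to K\ltimes B$ is a weak equivalence for every invariant ball $B$ in a representation.

Given a Haar system, let $\Sigma_{m+1}$ be the closure of $\bigcup_{y\in K_m}\supp\mu_y$. It equals $\theta(\supp c)$ for any presentation of the kernel. It is proper over $K_m$, and $d_i\Sigma_{m+1}\subset\Sigma_m$ for $i\le m$ and $m\ge1$. By enlarging the $O_m$ in turn, we can arrange that $\Omega$ contains a given compact subset of $\bigsqcup K_m$ and is \emph{closed under cones}:
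\begin{equation}\label{eq:cones}
\Sigma_{m+1}\cap d_{m+1}^{-1}(\Omega_m)\subset\Omega_{m+1}.
\end{equation}

\section{Linearization}

\subsection{Morita equivalence}

A simplicial map $Z\to X$ of Lie $n$-groupoids is a \emph{hypercover} if all the maps
\begin{equation}\label{eq:hyper}
Z_m\to\hom(\pD[m],Z)\times_{\hom(\pD[m],X)}X_m
\end{equation}
are surjective submersions. Two Lie $n$-groupoids are \emph{Morita equivalent} if they have a common hypercover. This is an equivalence relation \cite{z:kan, z:tgpd}.

Our construction produces \emph{semi-simplicial} maps, that is, smooth maps commuting with faces but perhaps not with degeneracies. The next lemma shows that these are generalized morphisms in the usual sense.

\begin{lemma}\label{lemma:morita}
\begin{enumerate}
\item Weakly equivalent Lie $n$-groupoids are Morita equivalent.
\item There is a weak equivalence $X\to X^+$ of Lie $n$-groupoids such that simplicial maps $Y\to X^+$ are the same as semi-simplicial maps $Y\to X$. In particular, semi-simplicially isomorphic Lie $n$-groupoids are Morita equivalent.
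\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is Brown's factorization, as in \cite{bg, rz}. For a weak equivalence $Y\to X$, put $Z=Y\times_XX^{\D[1]}$. Both projections are Kan fibrations of simplicial manifolds and weak equivalences. Hence $Z\to X$ and $Z(T)_t\to Z\times_XX(T)_t$ are trivial fibrations of simplicial sets. So \eqref{eq:hyper} is onto and has local sections through every point. The same holds for $Z\to Y$.

(2) For a simplicial set $A$, form $A'$ by forgetting the degeneracies and adding them freely. This preserves colimits and inclusions, and $A'\to A$ is a weak equivalence \cite{rs}. The right adjoint is $X^+_m=\hom(\D[m]',X)$, and it follows that $X\to X^+$ is a weak equivalence on Kan complexes.

It remains to see that $X^+$ is a Lie $n$-groupoid. Let $A$ be contractible and finite in each degree. By the small object argument, $\sk_{n+1}A\to A$ factors through some $A_1$ obtained from a point by filling finitely many horns. By \eqref{eq:cosk}, $\hom(A,X)=\hom(\sk_{n+1}A,X)$. This is a smooth retract of the manifold $\hom(A_1,X)$, hence a manifold. By \eqref{eq:fib}, restriction along an inclusion of two such $A$ is a surjective submersion. It is bijective if the two have the same $(n-1)$-skeleton, since homotopic $n$-simplices are equal. Apply this to $\Lambda[m,j]'\subset\D[m]'$.
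\end{proof}

\subsection{The slice theorem}

\begin{thm}\label{thm:slice}
Let $X$ be a Lie $n$-groupoid, $K$ a compact Lie $n$-group, and $\iota:K\to G_x$ a smooth simplicial map. There are a bounded model $\Omega$ of $K$, an invariant open ball $B\subset N_x$, and a semi-simplicial map
\[
\phi:\Omega\ltimes B\longrightarrow X
\]
such that $\phi(y,0)=\iota(y)$ and $T_0\phi_0$ induces the identity of $N_x$. The model $\Omega$ may be taken to contain any given compact subset of $\bigsqcup K_m$.
\end{thm}

For $n=1$ we have $\Omega=K$, and $\phi$ is a homomorphism of Lie groupoids. Thus every compact subgroup of an isotropy group of any Lie groupoid acts linearly on a slice, through arrows of the groupoid.

\begin{proof}
Choose a Haar system, a bounded model satisfying \eqref{eq:cones}, and an invariant unit ball $B\subset N=N_x$. Put $Y=\Omega\ltimes B$. The measures $\mu_{(y,v)}=\mu_y\times\delta_v$ are carried by cones in $Y$ and satisfy \eqref{eq:haar}. Write $\tau(q)\in B$ for the tip of a cone $q$. We shall deform the map $\phi^0(y,v)=\iota(y)$.

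Step 1: \emph{transport from the tip.} We construct linear maps $C_m(z):T_{\mathrm{tip}(z)}X_0\to T_zX_{m+1}$, smooth in $z\in X_{m+1}$, with
\[
C_{-1}=\mathrm{id},\qquad Td_i\circ C_m(z)=C_{m-1}(d_iz)\quad(0\le i\le m).
\]
By induction the $C_{m-1}(d_iz)$ together take values in the tangent space of $\hom(\Lambda[m+1,m+1],X)$. We lift them by a right inverse of the derivative of the horn projection.

Choose vector fields $\xi_v$ on $X_0$, linear in $v\in N$, such that $\xi_v(x)$ has class $v$. Put $a_m(z,v)=Td_{m+1}\,C_m(z)\,\xi_v$. Then
\begin{equation}\label{eq:a}
a_m(z,v)\in T_{d_{m+1}z}X_m,\qquad Td_i\,a_m(z,v)=a_{m-1}(d_iz,v)\quad(m\ge1,\ i\le m).
\end{equation}
For $g\in(G_x)_1$ the class of $a_0(g,v)$ in $N$ is $gv$.

Step 2: \emph{the equation.} For $m\le n+2$, embed $X_m$ as a closed submanifold of a Euclidean space $E_m$. Choose a smooth vector valued function $e_m$ on $E_m$ with zero set $X_m$ and with $\ker Te_m=TX_m$ along $X_m$. Extend the $d_i$ and $a_m$ smoothly to these Euclidean spaces, keeping $a_m$ linear in $v$. By \eqref{eq:cosk} there is a smooth $\Psi:(E_{n+1})^{n+3}\to E_{n+2}$ with $\Psi(\partial z)=z$ for $z\in X_{n+2}$.

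Our unknowns are maps $\phi_m:Y_m\to E_m$ for $m\le n+1$. We abbreviate $\phi_{n+2}(q)=\Psi((\phi_{n+1}(d_jq))_j)$, and consider
\begin{equation}\label{eq:ode}
\frac{\partial}{\partial t}\phi^t_m(p)=\int a_m\big(\phi^t_{m+1}(q),\tau(q)\big)\,d\mu_p(q)\qquad(0\le m\le n+1),
\end{equation}
with initial value $\phi^0$.

Let $\mathcal C^k$ be the Banach space of families $(\phi_m)$ with bounded continuous derivatives up to order $k$, for fixed Riemannian metrics on the $K_m$. The $\Omega_m$ are relatively compact and the kernels are smooth. So by \eqref{eq:cones} the right hand side $\mathcal V(\phi)$ of \eqref{eq:ode} is a map $\mathcal C^k\to\mathcal C^k$, Lipschitz on bounded sets. In the chain rule the derivatives of top order occur linearly. Hence for $k\ge1$
\[
\|\mathcal V(\phi)\|_k\le c_k\big(\|\phi\|_{k-1}\big)\,(1+\|\phi\|_k)
\]
with increasing functions $c_k$. The equation has a solution in $\mathcal C^0$ on some interval $[0,\epsilon]$. By this estimate, Gronwall's lemma and induction on $k$, it exists in every $\mathcal C^k$ on the same interval. So each $\phi^t$ is smooth.

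Step 3: \emph{$\phi^t$ is a semi-simplicial map to $X$.} Let $\delta(t)$ be the supremum of the norms of the defects
\[
e_m(\phi_m^t(p)),\qquad d_i\phi_m^t(p)-\phi_{m-1}^t(d_ip)\qquad(p\in Y_m,\ m\le n+1).
\]
We claim that for each $q\in Y_{m+1}$, $m\le n+1$, there is $z\in X_{m+1}$ with
\begin{equation}\label{eq:near}
\phi^t_{m+1}(q)=z+O(\delta(t)),\qquad\phi_m^t(d_jq)=d_jz+O(\delta(t))\quad\text{for all }j,
\end{equation}
uniformly in $q$ and $t$. We use an elementary fact. If the solutions of a finite system of smooth equations form a nonempty submanifold, whose tangent spaces are the solutions of the linearized system, then on bounded sets the distance to it is bounded by a multiple of the defect.

For $m\le n$ apply this to $e_{m+1}=0$. For $m=n+1$ apply it to the system $e(u_\sigma)=0$, $d_iu_\sigma=u_{d_i\sigma}$, where $\sigma$ runs over the proper faces of $\D[n+2]$. Its solutions form $X_{n+2}$, and its linearized solutions form $TX_{n+2}$, by \eqref{eq:cosk} for the Lie $n$-groupoids $X$ and $TX$. This proves \eqref{eq:near}.

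By \eqref{eq:haar} and $\tau(d_iq)=\tau(q)$, the time derivatives of the two defects are the integrals against $\mu_p$ of
\begin{gather*}
Te_m\big(\phi_m(p)\big)\,a_m\big(\phi_{m+1}(q),\tau(q)\big),\\
Td_i\big(\phi_m(p)\big)\,a_m\big(\phi_{m+1}(q),\tau(q)\big)-a_{m-1}\big(\phi_m(d_iq),\tau(q)\big).
\end{gather*}
Here $p=d_{m+1}q$. By \eqref{eq:a} both expressions vanish when the values of $\phi$ are replaced by $z$ and its faces. So both are $O(\delta(t))$. Since $\delta(0)=0$, Gronwall's lemma gives $\delta=0$. By \eqref{eq:cosk}, $\phi^t$ extends uniquely to all higher degrees.

Step 4: \emph{the first order term.} Since $a_m(z,0)=0$, we have $\phi^t(y,0)=\iota(y)$. At $t=0$,
\[
\frac{\partial}{\partial t}\phi^t_0(v)=\int a_0\big(\iota(g),g^{-1}v\big)\,d\mu_{pt}(g),
\]
and the class of this vector in $N$ is $v$. So $T_0\phi_0^t$ induces a map $l_t=t\cdot\mathrm{id}+o(t)$ of $N$, which is invertible for small $t>0$. Differentiating the two ends of $\phi_1^t(g,v)$ in $v$ shows that $l_t$ is equivariant. We take $\phi(y,v)=\phi^t(y,l_t^{-1}v)$ on a smaller ball.
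\end{proof}

\subsection{Proper Lie $n$-groupoids}

\begin{thm}\label{thm:lin}
Let $X$ be a proper Lie $n$-groupoid and $x\in X_0$. Then $G_x$ is compact, and the restriction of $X$ to some saturated open neighbourhood of $x$ is Morita equivalent to $G_x\ltimes N_x$.
\end{thm}
\begin{proof}
By Lemma \ref{lemma:slice}, $G=G_x$ is compact and we may replace $X$ by $X|_S$. Choose a bounded model $U$ of $G$, defined by sets $O_m$. Apply Theorem \ref{thm:slice} to the identity of $G$, with $\Omega_m\supset\overline O_m$ for $m\le n+2$. Then $U\subset\Omega$.

The map $\phi_m$ is the identity on $\Omega_m\times\{0\}$, and $\Omega_m$ is open in a fibre of the submersion $X_m\to X_0$. Moreover $\phi_m$ covers $\phi_0$, a local diffeomorphism at $0$. So $\phi_m$ is an open embedding near $C\times\{0\}$ for each compact $C\subset\Omega_m$. For $m\le n+1$ we take for $C$ the union of $\overline O_m$ and the faces of $\overline O_{m+1}$. Choose $r_0$ so that $\phi_m$ is an open embedding near $C\times B_{r_0}$, where $B_r$ is the ball of radius $r$.

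Put $\widetilde O_m=\phi_m(O_m\times B_{r_0})$, and $W^r=\phi(U\ltimes B_r)$ for $r\le r_0$. By injectivity,
\begin{equation}\label{eq:w}
W_m^r=\{z\in\widetilde O_m:\text{ all faces of $z$ lie in }W^r_{m-1}\}\qquad(1\le m\le n+1).
\end{equation}
By \eqref{eq:cosk} the same holds in higher degrees with $X_m$ in place of $\widetilde O_m$. So $W^r$ is open in $X$, and $\phi:U\ltimes B_r\to W^r$ is a semi-simplicial isomorphism. As $r\to0$, the set $W^r_{m-1}$ enters any neighbourhood of $\overline U_{m-1}$, whose degeneracies lie in $\widetilde O_m$. By \eqref{eq:w} and induction, $W^r$ is closed under the degeneracies of $X$ for small $r$.

We claim that for small $r$ each $m$-simplex of $X$ with faces in $W^r$ is homotopic to one in $W^r$. Only $m\le n+1$ needs proof. Suppose that $z_i\in X_m$ are counterexamples for radii $r_i\to0$. Their boundaries lie in a compact set. By properness, after homotopies and passage to a subsequence, $z_i$ converges to a simplex $y\in G_m$ with faces in $\overline U_{m-1}$. This $y$ is homotopic to some $y'\in O_m$. Since $R_m\to X_m$ is a submersion, the $z_i$ are homotopic to simplices converging to $y'$. For large $i$ these lie in $\widetilde O_m$, hence in $W^{r_i}_m$ by \eqref{eq:w}. This is a contradiction.

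Fix such an $r$, and put $S=W_0^r$. We obtain
\[
G\ltimes N_x\cong G\ltimes B_r\longleftarrow U\ltimes B_r\overset{\phi}{\cong}W^r\longrightarrow X|_S\longrightarrow X|_{\widetilde S}.
\]
The first isomorphism is a radial rescaling. The three arrows are weak equivalences by Lemmas \ref{lemma:full} and \ref{lemma:slice}. Now apply Lemma \ref{lemma:morita}.
\end{proof}

In particular the orbit space of $X$ is locally $N_x/\pi_1(G_x)$, and for $m\ge2$ the isomorphism class of $\pi_m(G_x)$ is locally constant in $x$.

\begin{remark}
The conditions with $m\ge2$ in Definition \ref{def:proper} cannot be dropped. The crossed modules $\R\to S^1$, $a\mapsto e^{ita}$, form a Lie $2$-groupoid over the line $t\in\R$, with $X_1=\R\times S^1$ proper over $\R\times\R$. Its isotropy has $\pi_1=S^1$ at $t=0$ and trivial $\pi_1$ elsewhere. In the linear model at $0$, the isotropy has $\pi_1=S^1$ everywhere.
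\end{remark}

\section{Singular foliations}

A \emph{singular foliation} $\cF$ on $M$ is a locally finitely generated sheaf of modules of vector fields, closed under the bracket. The flows of its sections preserve it. Let $L$ be a compact leaf. Identify a tubular neighbourhood with the normal bundle $N$, and let $h_t$ be multiplication by $t$. A section $X$ of $\cF$ is tangent to $L$, so $h_t^*X$ extends smoothly to $t=0$. The limits generate a singular foliation $\cF^\lin$ on $N$, the {\bf linearization} of $\cF$.

Let $H$ be the holonomy groupoid of Androulidakis--Skandalis \cite{as}. In general it is only a topological groupoid. By Debord's theorem \cite{debord} (see also \cite{az1}), its restriction $H_L$ to a leaf is a transitive Lie groupoid with connected source fibres. The fibre of its Lie algebroid at $x$ is $\cF/I_x\cF$, where $I_x$ is the ideal of $x$. Its isotropy group is the \emph{holonomy group} of $L$.

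\begin{thm}\label{thm:fol}
Let $L$ be a compact leaf of $\cF$ with compact holonomy group. Then there is a diffeomorphism between neighbourhoods of $L$ in $N$ and in $M$, equal to the identity on $L$, which takes $\cF^\lin$ to $\cF$.
\end{thm}

For a regular foliation this is Reeb's stability theorem. If $L$ is a point, the holonomy group is connected, so Weyl's theorem gives:

\begin{cor}\label{cor:conn}
Suppose that $\cF$ vanishes at $x$ and that $\mathfrak g=\cF/I_x\cF$ is semisimple of compact type. Then in suitable coordinates near $x$ the module $\cF$ is generated by the linear action of $\mathfrak g$ on $T_xM$.
\end{cor}

The scheme of the proof is that of \cite{cs, meinrenken}: rescale, average a vector field, and take its flow. The difficulties are that there is no Lie groupoid to average over, and that $\cF$ is not known to be closed under limits.

\subsection{Random multiplication}

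Given complete vector fields $X_1,\dots,X_r$, put $e(\lambda)=\exp(\sum\lambda_iX_i)$. For $p=(p_1,\dots,p_\ell)\in\R^{r\ell}$ put $\Phi_p=e(p_1)\cdots e(p_\ell)$.

\begin{defi}\label{def:random}
A \emph{random multiplication} on $(M,\cF)$ consists of the following data:
\begin{itemize}
\item complete generators $X_1,\dots,X_r$ of $\cF$;
\item a product $Q\subset\R^{r\ell}$ of closed balls about $0$, and a smooth compactly supported probability density $\kappa$ on $\R^{r\ell}$ which is positive on $Q$;
\item finitely many smooth maps $m_i(a,p,y,w)$ to the interior of $Q$, defined on open subsets of $\R^{r\ell}\times Q\times M\times\R^{j_i}$, which are submersions in $(a,w)$;
\item smooth weights $c_i\ge0$, with supports in these open sets and proper over $M$.
\end{itemize}
We require
\begin{equation}\label{eq:mult}
\Phi_a\Phi_p(y)=\Phi_{m_i(a,p,y,w)}(y),\qquad\sum_i\int c_i\,dw=\kappa(a).
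\end{equation}
The measure $\sum_i(m_i)_*(c_i\,da\,dw)$ on $Q$ has a smooth density $\sP(p',p,y)$. We also require that it be bounded below by a positive constant, for all $p$, $y$ and all $p'$ in a fixed neighbourhood of $0$.
\end{defi}

By induction from \eqref{eq:mult}, every composite of maps $e(\lambda)$ is locally of the form $y\mapsto\Phi_{f(y)}(y)$, with $f$ smooth and $Q$-valued. So the leaf through $y$ is $\{\Phi_p(y):p\in Q\}$. It is compact and embedded.

\begin{lemma}\label{lemma:exist}
Under the hypothesis of Theorem \ref{thm:fol}, there are arbitrarily small saturated open neighbourhoods of $L$ with a random multiplication.
\end{lemma}
\begin{proof}
We use the following facts on bi-submersions \cite[Sections 2, 3]{as}, \cite{az1}. If the $X_i$ generate $\cF$ near $x$, then $\R^r\times M$, with source $y$ and target $e(\lambda)y$, is a bi-submersion near $(0,x)$. It is \emph{minimal} if the $X_i$ give a basis of $\cF/I_x\cF$. Composites of such bi-submersions map openly to $H$, and their images cover $H$. Two points have the same image exactly when they carry a common germ of a diffeomorphism. At a point which carries the identity, any bi-submersion has a submersion to a minimal one, commuting with source and target and taking the point to $(0,x)$.

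Choose compactly supported $X_i$ generating $\cF$ near $L$. For a small ball $D\subset\R^r$, the space $D^\ell\times M$ with target $\Phi_p(y)$ is a bi-submersion near $D^\ell\times L$. The images of the $D^\ell\times L$ form an increasing open cover of $H_L$, which is compact. So we can choose $\ell$ and $Q\subset D^\ell$ such that $\operatorname{int}Q\times L$ maps onto $H_L$. Take $\kappa$ with support in $D^\ell$.

Let $(a,p,x)\in D^\ell\times Q\times L$, and let $(p',x)$, with $p'\in\operatorname{int}Q$, represent the product of $(a,\Phi_px)$ and $(p,x)$. Translate a minimal bi-submersion at $x'=\Phi_{p'}x$ by $\Phi_{p'}$. Both $D^\ell\times D^\ell\times M$ at $(a,p,x)$ and $D^\ell\times M$ at $(p',x)$ submerse onto it, say by $g$ and $g'$. The map $g$ is submersive along the source fibres in the variable $a$ alone. Indeed the $a$-derivatives of $\Phi_a$ span $\cF/I_{x'}\cF$, and the target is minimal. Complete $g'$ to a local diffeomorphism $(g',w)$, and define $m(a,p,y,w)$ by applying its inverse to $(g(a,p,y),w)$. This is a map as in Definition \ref{def:random}, with value $p'$ at the given point.

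For each $(p,x)\in Q\times L$ we may choose $a\in Q$ representing the inverse, and $p'=0$. By the implicit function theorem the equation $m=0$ remains solvable for nearby $(p,x)$. So we can choose finitely many $m_i$, and bump functions $b_i\geq 0$ in their domains, with two properties. First, $b=\sum\int b_i\,dw$ is positive on $\supp\kappa\times Q\times L$. Second, over each $(p,x)\in Q\times L$ some $b_i$ is positive at a point with $a\in Q$ and $m_i=0$. Put $c_i=\kappa b_i/b$. Then $\sP(0,p,x)>0$ on $Q\times L$, so all requirements hold for $y$ in a small neighbourhood $M_1$ of $L$. By \eqref{eq:mult}, the open set $\{y:\Phi_p(y)\in M_1\text{ for all }p\in Q\}$ is invariant under all $e(\lambda)$.
\end{proof}

\subsection{Lemmas}

In this subsection $(M,\cF)$ is any singular foliation with a random multiplication. For a module $\cJ$ of vector fields, let $j^k_y\cJ$ be the space of $k$-jets at $y$ of its sections. Let $\overline\cJ$ consist of the vector fields whose $k$-jet at $y$ lies in $j^k_y\cJ$ for all $k$ and $y$. It is closed in the $C^\infty$ topology. By Krull's theorem, the Taylor series of its elements lie in the module generated by the Taylor series of $\cJ$.

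For a vector field $Z$ and a smooth map $q:M\to L^1(Q)$, put
\[
\langle Z,q\rangle(y)=\int_Q(\Phi_p^*Z)(y)\,q_y(p)\,dp .
\]

\begin{lemma}\label{lemma:av}
There is a smooth family $q^\infty$ of probability densities on $Q$ such that $\Av Z=\langle Z,q^\infty\rangle$ satisfies
\[
\Phi_g^*\Av Z-\Av Z\in\overline\cJ\quad(g\in Q),\qquad[X_i,\Av Z]\in\overline\cJ .
\]
This holds for every $Z$ with $\cJ=\cF$. If $Z$ vanishes on a leaf with ideal $I$, it holds with $\cJ=I\cF$.
\end{lemma}
\begin{proof}
The kernel $\sP$ defines mass preserving positive operators $\sP_y$ on $L^1(Q)$, smooth in $y$. By the lower bound on $\sP$, they have nor	m at most some $\theta<1$ on the subspace of mass zero (Doeblin's argument). So $\sP_y$ has a unique fixed probability density $q_y^\infty$, and it depends smoothly on $y$. Since $q^\infty=\sP q^\infty$, it is also smooth in $p$, with support in the interior of $Q$. On the subspace of mass zero, the $k$-th derivatives of $\sP_y^j$ in $y$ are locally $O(j^k\theta^{j-k})$. Hence $\sP^jq\to q^\infty$ with all derivatives, for every smooth $q$ of mass one.

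Write $\equiv$ for congruence modulo $\overline\cJ$. Suppose that a diffeomorphism $\Psi$ is locally $y\mapsto\Phi_{f(y)}(y)$. By involutivity, $\Theta=(T\Phi_p)^{-1}\partial_p\Phi_p$ is a combination of the $X_i$ with coefficients smooth in $(p,y)$. The chain rule gives
\begin{equation}\label{eq:chain}
(\Phi_p^*Z)(y)\big|_{p=f(y)}=(\Psi^*Z)(y)+\Theta\cdot df(\Psi^*Z)(y).
\end{equation}
For the maps $\Psi=\Phi_a\Phi_p$ the last term is a section of $\cJ$. Put $\Pi Z=\int\Phi_a^*Z\,\kappa(a)\,da$. Integrating \eqref{eq:chain} with $f=m_i$ against $c_iq$ yields
\begin{equation}\label{eq:left}
\langle Z,\sP q\rangle\equiv\langle\Pi Z,q\rangle .
\end{equation}
In particular $\Av\Pi Z\equiv\Av Z$.

Next fix $g\in Q$. We have
\[
(\Phi_g^*\Av Z)(y)=\int\big((\Phi_a\Phi_g)^*Z\big)(y)\,q^\infty_{\Phi_gy}(a)\,da .
\]
Insert $1=\sum_i\int c_i(a,g,y,w)\,dw/\kappa(a)$ and use \eqref{eq:chain} again. Since the $m_i$ are submersions in $(a,w)$, we obtain a smooth $q'$ of mass one, independent of $Z$, such that $\Phi_g^*\Av Z\equiv\langle Z,q'\rangle$. Together with \eqref{eq:left} this gives
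\[
\langle Z,\sP^jq'\rangle\equiv\langle\Pi^jZ,q'\rangle\equiv\Phi_g^*\Av\Pi^jZ\equiv\Phi_g^*\Av Z .
\]
Letting $j\to\infty$ proves the first claim. Differentiating at $g=0$ proves the second.
\end{proof}

Let $N_y$ be the normal space of the leaf through $y$, and let $d$ be the dimension of this leaf. The constant combinations of the $X_i$ which vanish at $y$ act linearly on $N_y$, through a Lie algebra $\fh_y\subset\mathfrak{gl}(N_y)$. By the splitting theorem \cite[Section 1]{as}, the linearization along the leaf has, in suitable coordinates $(u,v)\in\R^d\times N_y$ near $y$, the generators
\begin{equation}\label{eq:gens}
\partial/\partial u_1,\ \dots,\ \partial/\partial u_d,\quad\text{and a basis of }\fh_y .
\end{equation}

\begin{lemma}\label{lemma:formal}
The dimension of $j^k_y\cF$ depends only on $k$, $d$ and the conjugacy class of $\fh_y\subset\mathfrak{gl}(N_y)$.
\end{lemma}
\begin{proof}
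Let $I$ be the ideal of the leaf. A vector field $\cE$ is \emph{Euler-like} if it vanishes on the leaf and $\cE f-f\in I^2$ for $f\in I$. Such a field is the Euler field of a tubular neighbourhood \cite{blm}. The operator $\Av$ preserves Euler-like fields. So by Lemma \ref{lemma:av} there is a tubular neighbourhood with $[\cE,X_i]\in\overline{I\cF}$.

Pass to Taylor series at $y$, denoted by hats. The operator $\operatorname{ad}\cE$ preserves $\widehat I\widehat\cF$ and is diagonalizable on each jet space. The component of $X_i$ of weight zero is its linearization $X_i^\lin$. On each jet space, $X_i-X_i^\lin$ is a polynomial in $\operatorname{ad}\cE$ applied to $[\cE,X_i]$. So it lies in $\widehat I\widehat\cF$. By Nakayama's lemma the $X_i^\lin$ generate $\widehat\cF$, and the claim follows from \eqref{eq:gens}.
\end{proof}

A condition $[Z,\cF]\subset\overline\cF$ does not in general make the flow of $Z$ preserve $\overline\cF$, because of flat functions. Compactness excludes this phenomenon.

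\begin{lemma}\label{lemma:flow}
Let $Z=\Av Z_0$ and let $\psi_s$ be its local flow. Then $\psi_s$ takes $j^k_y\cF$ to $j^k_{\psi_sy}\cF$, for all $k$, whenever $\psi_sy$ is defined.
\end{lemma}
\begin{proof}
Put $y_s=\psi_sy$ and $V^k_s=j^k_y(\psi_s^*\cF)$. This space is spanned by the jets of the fields $f\psi_s^*X_i$, with $f$ a monomial. By Lemma \ref{lemma:av} the $s$-derivatives of these jets lie in $V_s^k$. So $V^k_s$ is constant as soon as its dimension is. The dimension is lower semicontinuous in any case.

\emph{The case $k=0$.} The relation of lying on the same leaf is $\mathcal R=\{(y,\Phi_py):y\in M,\ p\in Q\}$, which is closed in $M\times M$. Given one of its points, choose $\lambda$ with $\sum\lambda_iX_i(y)=(\Phi_p^*Z-Z)(y)$. The curve $s\mapsto(\psi_sy,\Phi_pe(s\lambda)\psi_sy)$ lies in $\mathcal R$ and has initial velocity $(Z,Z)$. A closed set to which a smooth vector field is tangent in this sense is invariant under the flow \cite{brezis}. So $\psi_s$ and $\psi_{-s}$ map pieces of leaves into leaves, and $d$ is constant along $y_s$. We use $\psi_s$ to identify all the $N_{y_s}$.

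\emph{The case $k=1$.} We have $\dim V_s^1=d+d\dim M+\dim\fh_{y_s}$, so it suffices to prove that $\dim\fh_{y_s}$ is upper semicontinuous. Let $\Gamma_y\subset GL(N_y)$ be the group induced by those composites of maps $e(\lambda)$ which fix $y$. By \eqref{eq:chain}, each of its elements is induced by some $\Phi_p$ with $p\in Q$ and $\Phi_py=y$. So $\Gamma_y$ is compact.

The $X_i$ lift to the frame bundle of the normal bundle of the leaf, where they generate an involutive module of rank $d+\dim\fh_y$. The orbit of a frame at $y$ is a second countable manifold of this dimension. It submerses onto the leaf with fibre $\Gamma_y$. Hence $\fh_y$ is the Lie algebra of $\Gamma_y$.

Now let $s_i\to s$, and let $\xi_i\in\fh_{y_{s_i}}$ converge to $\xi$. For each real $\tau$, the element $\exp(\tau\xi_i)$ is induced by some $\Phi_{p_i}$ with $p_i\in Q$. Passing to a convergent subsequence, we get $\exp(\tau\xi)\in\Gamma_{y_s}$. So $\xi\in\fh_{y_s}$, which gives upper semicontinuity.

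\emph{The general case.} Since $V_s^1$ is constant, so is $\fh_{y_s}$. By Lemma \ref{lemma:formal}, $\dim V_s^k$ is constant for all $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fol}}

By Lemma \ref{lemma:exist} we may assume that $M$ is an open neighbourhood of $L$ in $N$ and has a random multiplication. Consider
\[
\widetilde M=\{(v,t)\in N\times\R: tv\in M\}.
\]
The vector fields $\widetilde X_i(v,t)=(h_t^*X_i)(v)$ are smooth and complete on $\widetilde M$, and tangent to the levels of $t$. They generate a singular foliation $\widetilde\cF$, which restricts to $\cF^\lin$ at $t=0$ and to $\cF$ at $t=1$. The maps $m_i(a,p,tv,w)$ and the weights $c_i(a,p,tv,w)$ form a random multiplication on it. Indeed \eqref{eq:mult} holds for $t\ne0$ by conjugation, and for $t=0$ by continuity.

Put $Z=\Av(\partial/\partial t)$. The maps $\Phi_p$ of $\widetilde M$ preserve $t$, and on $L\times\R$ they do not depend on $t$. So $Zt=1$, and $Z=\partial/\partial t$ along $L\times\R$. The time one flow of $Z$ is therefore defined near $L\times\{0\}$. It gives a diffeomorphism $\psi$ between neighbourhoods of $L$ in $N$ and in $M$, equal to the identity on $L$. By Lemma \ref{lemma:flow}, restricted to the levels $t=0$ and $t=1$, the modules $\psi^*\cF$ and $\cF^\lin$ have the same jets at every point.

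It remains to show that they are equal near each $x\in L$. Let $Y_1,\dots,Y_e$ be the polynomial generators \eqref{eq:gens} of $\cF^\lin$. By Malgrange's theorem \cite[Chapter VI]{malgrange}, a smooth vector field belongs to the module generated by finitely many analytic ones as soon as its Taylor series at every point does. Hence $\psi^*\cF\subset\cF^\lin$ near $x$.

Conversely, choose sections $Y_a'=\sum_bf_{ab}Y_b$ of $\psi^*\cF$ with the same $1$-jets at $x$ as the $Y_a$. The form of \eqref{eq:gens} forces $f_{ab}(x)=\delta_{ab}$. So the matrix $(f_{ab})$ is invertible near $x$, and the $Y_a$ are sections of $\psi^*\cF$. \qed

\end{document}
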